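\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\eps{\varepsilon}
\def\Prob{{\sf P}}
\def\E{{\sf E}}
\def\R{{\mathbb R}}
\def\bG{{\mathbf G}}
\def\WW{{\cal W}}
\def\EE{{\cal E}}
\def\HS{{\rm HS}}
\def\tv{d_{\rm TV}}

\begin{document}

\title{A Polynomial Inverse Counting Lemma:\\
Subgraph Frequencies, Sampling and the Cut Distance}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Borgs, Chayes, Lov\'asz, S\'os and Vesztergombi proved that two graphs
in which all $k$-node graphs have nearly the same density are at cut
distance $O(1/\sqrt{\log k})$. We improve this bound to $O(k^{-1/4})$,
and show that no bound better than $O(k^{-1/2})$ is possible.

We determine the exponent in two related settings. If the densities of
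all graphs of maximum degree at most $k$ agree, then the cut distance
is at most $12/\sqrt k$, and this is optimal up to the constant. If two
graphs have $\exp(k^{o(1)})$ nodes and their $k$-node samples are close
in total variation, then the cut distance is at most $k^{-1/2+o(1)}$,
and this exponent is optimal.
\end{abstract}

\tableofcontents

\section{Introduction}

In this paper we ask how accurately a large dense graph is determined
by the frequencies of its small subgraphs. The question arises in
several forms.

\smallskip

{\it Graph Limits:} The main theorem of Borgs, Chayes, Lov\'asz, S\'os
and Vesztergombi \cite{BCLSV} says that the homomorphism densities
$t(F,G_n)$ converge for all $F$ exactly when $(G_n)$ is Cauchy in the
cut distance $\delta_\square$. Its difficult half is the {\it Inverse
Counting Lemma}: if $|t(F,U)-t(F,W)|\le 3^{-k^2}$ for all $F$ on $k$
nodes, then
\begin{equation}\label{old}
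\delta_\square(U,W)\le \frac{22}{\sqrt{\log_2 k}}.
\end{equation}
To certify distance $\eps$ in this way, one has to count subgraphs
whose size is exponential in $1/\eps^2$.

{\it Quasirandom Graphs:} Closeness to a constant graphon is certified
by the edge and the $4$-cycle, with polynomial bounds \cite{CGW}. More
generally, every step function is determined by finitely many densities
\cite{LS}, but the graphs used there grow with the number of steps.

{\it Hypothesis Testing:} Suppose that we see a random $k$-node sample
from one of two known graphs at distance $\eps$. How large must $k$ be
before we can tell which of the two was sampled?

\medskip

To our knowledge, the order of magnitude in \eqref{old} has not been
improved; see \cite[Chapter 10]{Lov}, and \cite{ADW} for an extension
with the same logarithmic rate. The proof in \cite{BCLSV} shows that a
$k$-node sample lies within $O(1/\sqrt{\log k})$ of the graphon it
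comes from, and then applies the triangle inequality. Klopp and
Verzelen \cite{KV} proved that this sampling bound is optimal, so that
route cannot give more. For step functions with $2\le N\le k$ steps
they found the optimal sampling rate $\sqrt{N/(k\log N)}$. Polynomial
rates that do not depend on $N$ are known for individual parameters,
such as the cut norm and the maximum cut \cite{AFKK,RV,BK}. The
comparison of fractional and integer overlays in \cite{BCLSV} has also
been sharpened recently \cite{BGG}.

We prove that the right hand side of \eqref{old} can be replaced by
$Ck^{-1/4}$, and construct graphs showing that it cannot be made
$o(k^{-1/2})$. We do not close the gap between these exponents in
general. We do reach the exponent $1/2$ for graphs with
subexponentially many nodes, and we find the exact order $k^{-1/2}$
when $k$ bounds the degrees of $F$ instead of its size.

Our proof never compares a graphon with its sample. If the samples of
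$U$ and $W$ can be coupled so that they coincide, then we obtain $k$
matched pairs of points, and we try to turn this matching into an
overlay of $U$ and $W$. We reveal a short description of the matching,
namely a rounded Gram matrix of the leading eigenfunctions, and
consider the conditional distribution of one matched pair. This
distribution still aligns the eigenfunctions, and its marginals are
nearly uniform because little has been revealed. We do this at every
dyadic scale of the spectrum, and correct the marginals by a
transportation argument.

The paper is arranged as follows. Section~\ref{sec:results} contains
the definitions and the main results. In Section~\ref{sec:overlay} we
construct overlays from matched samples, and in
Section~\ref{sec:sampling} we use them to prove the results on samples
and on $k$-node densities. Section~\ref{sec:degree} treats bounded
degrees and the lower bound. We end with the remaining open problem. A
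random matrix estimate is proved in the appendix.

\section{Graphs and Graphons}\label{sec:results}

\subsection{Notation}

For an interval $I$, let $\WW_I$ be the set of symmetric Borel
functions $[0,1]^2\to I$; these are called {\it graphons}. For a simple
graph $F$ on $[k]$, put
\[
t(F,U)=\int_{[0,1]^k}\prod_{ij\in E(F)}U(x_i,x_j)\,dx.
\]
As in \cite{BCLSV}, a weighted graph on $N$ nodes is identified with a
step function with $N$ steps, so all our results apply to weighted
graphs.

Let $\mu$ be Lebesgue measure on $[0,1]$. An {\it overlay} is a
probability measure $\pi$ on $[0,1]^2$ with both marginals equal to
$\mu$. For functions $s,s'$ on $[0,1]^2$, set
\[
D_\pi(s,s')=\iint s(x,y)\,s'(x',y')\bigl(U(x,x')-W(y,y')\bigr)
\,d\pi(x,y)\,d\pi(x',y').
\]
The {\it cut distance} is
$\delta_\square(U,W)=\inf_\pi\sup_{s,s'}|D_\pi(s,s')|$, where $s,s'$
range over indicator functions. If they are allowed to take values in
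$[-1,1]$, the supremum grows by a factor of at most $4$.

A {\it uniform sample} is a sequence $x_1,\dots,x_k$ of independent
points with law $\mu$. For $U\in\WW_{[0,1]}$, the random graph
$\bG(k,U)$ on $[k]$ is obtained from a uniform sample by joining each
pair $l\ne m$ independently with probability $U(x_l,x_m)$. The total
variation distance of the laws of two random objects is denoted by
$\tv$.

We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator
norm, $\|\cdot\|_\HS$ for the Hilbert--Schmidt norm, and $\preceq$ for
the semidefinite order. Logarithms are natural unless a base is shown.
The letter $C$ denotes an absolute constant that may change from line
to line.

\subsection{Main Results}

\subsubsection{Densities Versus Cut Distance}

Our first theorem strengthens Theorems 2.7(b) and 3.7(b) of
\cite{BCLSV}.

\begin{theorem}\label{thm:count}
Let $U,W\in\WW_{[-1,1]}$ and $k\ge2$. Suppose that
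$|t(F,U)-t(F,W)|\le 2^{-k^2/4}$ for all simple graphs $F$ on $k$ nodes.

\smallskip
{\rm (a)} We have $\delta_\square(U,W)\le Ck^{-1/4}$.

\smallskip
{\rm (b)} If $U$ and $W$ are step functions with at most $N$ steps,
then
\[
\delta_\square(U,W)\le C(\log k)^2\sqrt{\frac{\log (kN)}{k}}.
\]
\end{theorem}

\subsubsection{Bounded Degrees and a Lower Bound}

If we bound the degrees of $F$ instead of the number of its nodes, then
the answer can be determined up to a constant factor.

\begin{theorem}\label{thm:degree}
Let $k\ge2$.

\smallskip
{\rm (a)} If $U,W\in\WW_{[-1,1]}$ and $t(F,U)=t(F,W)$ for all simple
graphs $F$ of maximum degree at most $k$, then
$\delta_\square(U,W)\le 12/\sqrt k$.

\smallskip
{\rm (b)} There are simple graphs $G,G'$ such that $t(F,G)=t(F,G')$ for
all these $F$, and $\delta_\square(G,G')\ge 1/(1280\sqrt k)$.
\end{theorem}

A graph on $k$ nodes has all degrees less than $k$. Hence (b) shows
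that the exponent in Theorem~\ref{thm:count}(a) cannot exceed $1/2$,
even if the densities are assumed to agree exactly.

\subsubsection{Sampling}

Theorem~\ref{thm:count} is a consequence of the following statement,
which has a much weaker hypothesis.

\begin{theorem}\label{thm:sample}
Let $U,W\in\WW_{[0,1]}$ and $k\ge2$, and suppose that
\[
\tv\bigl(\bG(k,U),\bG(k,W)\bigr)\le 1/2.
\]
Then conclusions {\rm (a)} and {\rm (b)} of Theorem~\ref{thm:count}
hold.
\end{theorem}

Thus two given graphons at distance $\eps$ can be told apart from
samples with $O(\eps^{-4})$ nodes. When $\log N=k^{o(1)}$, the bound in
(b) is $k^{-1/2+o(1)}$. This exponent is optimal in
Theorem~\ref{thm:sample} already for $N=2$. Indeed, let $U$ and $W$ be
the indicators of $[0,1/2]^2$ and $[0,p]^2$, where
$p=1/2+1/(4\sqrt k)$. By Pinsker's inequality their samples are at
total variation distance at most $1/\sqrt8$, while
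$\delta_\square(U,W)\ge p^2-1/4\ge 1/(4\sqrt k)$.

\section{Eigenfunctions and Overlays}\label{sec:overlay}

\subsection{Spectral Truncation}\label{sec:trunc}

We describe a graphon through the joint distribution of its leading
eigenfunctions, a point of view developed by Szegedy \cite{Sz}. Regard
$U\in\WW_{[-1,1]}$ as an operator on $L^2(\mu)$, with nonzero
eigenvalues $\lambda_a$ and orthonormal eigenfunctions $\psi_a$. Put
$U_x=U(x,\cdot)$. We use the representatives
$\psi_a(x)=\lambda_a^{-1}\langle U_x,\psi_a\rangle$, which are defined
everywhere. By Bessel's inequality,
\begin{equation}\label{bessel}
\sum_a\lambda_a^2\psi_a(x)^2\le1\quad\text{for all $x$},
\qquad\text{and}\qquad \sum_a\lambda_a^2\le 1.
\end{equation}

Let $\eps_j=2^{-j}$ for $j\ge0$. Let $\Lambda_j$ be the diagonal matrix
of the eigenvalues with $|\lambda_a|>\eps_j$, and let $f_j(x)$ be the
vector of the corresponding values $\psi_a(x)$. Its dimension is at
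most $\eps_j^{-2}$, and $|f_j(x)|\le1/\eps_j$.

Fix a smooth function $\chi:\R\to[0,1]$ that equals $1$ on $[-1,1]$ and
$0$ outside $[-2,2]$, and put $\varphi_j(t)=t(1-\chi(t/\eps_j))$. Then
$\varphi_j$ vanishes on $[-\eps_j,\eps_j]$, and
\begin{equation}\label{cutoff}
|\varphi_j(t)|\le|t|,\qquad |\varphi_j(t)-t|\le2\eps_j,\qquad
|\varphi_j(t)-\varphi_{j-1}(t)|\le4\eps_j.
\end{equation}
Given points $x_1,\dots,x_k$, let $X_j$ be the matrix with rows
$k^{-1/2}f_j(x_l)^\top$, and let
\[
K_j=X_j\,\varphi_j(\Lambda_j)\,X_j^\top .
\]
So $kK_j$ is the matrix of values of the truncated kernel
$\varphi_j(U)$ at these points.

For a second graphon $W$ and points $y_1,\dots,y_k$, we denote the
corresponding objects by $\Lambda_j'$, $g_j$, $Y_j$ and $K_j'$. Finally
we combine the two graphons, and put
\[
w_j(x,y)=\begin{pmatrix}f_j(x)\\ g_j(y)\end{pmatrix},\qquad
L_j=\begin{pmatrix}|\Lambda_j|&0\\0&|\Lambda_j'|\end{pmatrix},\qquad
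\Gamma_j=\frac1k\sum_{l=1}^k w_j(x_l,y_l)\,w_j(x_l,y_l)^\top .
\]
The dimension $d_j$ of $w_j$ is at most $2\eps_j^{-2}$.

\subsection{Conditioning a Sample}

For a probability measure $\nu\ll\mu$, let
$h(\nu)=\|\sqrt{d\nu/d\mu}-1\|_{L^2(\mu)}$ be its Hellinger distance
from $\mu$. The next lemma is a standard entropy estimate, familiar for
instance from Raz's work on parallel repetition \cite{Raz}.

\begin{lemma}\label{lem:cond}
Let $x_1,\dots,x_k$ be a uniform sample, and let $\xi$ be a random
variable on the same probability space with at most $e^H$ values. Let
$\mu_\xi$ be the average over $l\in[k]$ of the conditional law of $x_l$
given $\xi$. Then $\E\,h(\mu_\xi)^2\le H/k$.
\end{lemma}

\begin{proof}
Condition on a value of $\xi$ that has probability $p>0$. The
conditional law of the sample has density at most $1/p$, so its
relative entropy with respect to $\mu^k$ is at most $\log(1/p)$.
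Relative entropy with respect to a product measure is at least the sum
of the relative entropies of the marginals. By convexity, the relative
entropy of $\mu_\xi$ is therefore at most $k^{-1}\log(1/p)$. It is also
at least $h(\mu_\xi)^2$. Averaging over $\xi$ proves the lemma, since
the entropy of $\xi$ is at most $H$.
\end{proof}

\subsection{Correcting the Marginals}

For an $\R^k$-valued function $u$ and a probability measure $\sigma$,
let
\[
\|u\|_\sigma=\max_{|\zeta|=1}
\Bigl(\int\langle\zeta,u\rangle^2\,d\sigma\Bigr)^{1/2}.
\]
The following lemma combines several approximate overlays into a true
one. The error in the marginals of the $j$-th one is multiplied only by
the size of the $j$-th increment. On $[0,1]^2$, we regard $u_j$ as a
function of $x$ and $v_j$ as a function of $y$.

\begin{lemma}\label{lem:transport}
Let $u_j,v_j:[0,1]\to\R^k$, $0\le j\le J$, be bounded Borel functions
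with $u_0=v_0=0$. For $1\le j\le J$, let $\pi_j$ be a probability
measure on $[0,1]^2$ with marginals $\mu_j,\nu_j\ll\mu$. Suppose that
\[
\|u_i-v_i\|_{\pi_j}\le a_j\qquad\text{for }i\in\{j-1,j\},
\]
and that $u_j-u_{j-1}$ and $v_j-v_{j-1}$ have norm at most $b_j$ in
both $\|\cdot\|_\mu$ and $\|\cdot\|_{\pi_j}$. Then there is an overlay
$\pi$ such that for every unit vector $\zeta$,
\[
\int|\langle\zeta,u_J-v_J\rangle|\,d\pi\le
T:=2\sum_{j=1}^J\Bigl(a_j+b_j\bigl(h(\mu_j)+h(\nu_j)\bigr)\Bigr).
\]
\end{lemma}

\begin{proof}
For a probability measure $\kappa$ on the unit sphere of $\R^k$,
consider the seminorm
$|z|_\kappa=\int|\langle\zeta,z\rangle|\,d\kappa(\zeta)$. By Jensen's
inequality,
\begin{equation}\label{jensen}
\int|u|_\kappa^2\,d\sigma\le\|u\|_\sigma^2 .
\end{equation}
The couplings of the laws of $u_J$ and $v_J$ under $\mu$ form a weakly
compact convex set, and each of them lifts to an overlay. By the
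minimax theorem, it suffices to find for each $\kappa$ a coupling under
which $|u_J-v_J|_\kappa$ has mean at most $T$. By
Kantorovich--Rubinstein duality, this amounts to showing that
\begin{equation}\label{dual}
\int\ell(u_J)\,d\mu-\int\ell(v_J)\,d\mu\le T
\end{equation}
whenever $\ell:\R^k\to\R$ is $1$-Lipschitz with respect to
$|\cdot|_\kappa$.

Put $\alpha_j=\ell(u_j)-\ell(u_{j-1})$ and
$\beta_j=\ell(v_j)-\ell(v_{j-1})$. The left hand side of \eqref{dual}
is the sum over $j$ of
\[
\int(\alpha_j-\beta_j)\,d\pi_j+\int\alpha_j\,d(\mu-\mu_j)
-\int\beta_j\,d(\mu-\nu_j).
\]
Since
$|\alpha_j-\beta_j|\le|u_j-v_j|_\kappa+|u_{j-1}-v_{j-1}|_\kappa$, the
first term is at most $2a_j$. For the second, let $p=d\mu_j/d\mu$ and
write $1-p=(1-\sqrt p)(1+\sqrt p)$. By Cauchy--Schwarz, the bound
$|\alpha_j|\le|u_j-u_{j-1}|_\kappa$ and \eqref{jensen},
\[
\Bigl|\int\alpha_j\,d(\mu-\mu_j)\Bigr|\le
h(\mu_j)\bigl(\|\alpha_j\|_{L^2(\mu)}+\|\alpha_j\|_{L^2(\mu_j)}\bigr)
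\le2b_jh(\mu_j).
\]
In the same way the third term is at most $2b_jh(\nu_j)$.
\end{proof}

\subsection{From Matched Samples to Overlays}

We can now state our main tool. Note that the two samples may depend on
each other in an arbitrary way.

\begin{prop}\label{prop:main}
Let $U,W\in\WW_{[-1,1]}$, let $(x_l)$ and $(y_l)$ be uniform samples of
size $k$ on a common probability space, and let $\EE$ be an event of
probability at least $1/4$. Let $0<\rho_1\le\dots\le\rho_J$ and
$H_1,\dots,H_J\ge1$. Assume the following for all $1\le j\le J$.

\smallskip
{\rm (i)} On $\EE$ we have $\|X_J^\top X_J-I\|\le1/2$ and
$\|Y_J^\top Y_J-I\|\le1/2$.

\smallskip
{\rm (ii)} On $\EE$ we have $\|K_j-K_j'\|\le\rho_j$.

\smallskip
{\rm (iii)} The values taken by $\Gamma_j$ on $\EE$ can be divided
measurably into at most $e^{H_j}$ classes, so that any two members
$\Gamma,\Gamma'$ of one class satisfy
\[
L_j\Gamma'L_j\preceq 9L_j\Gamma L_j+\rho_j^2I.
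\]
Then
\[
\delta_\square(U,W)\le C\Delta,\qquad\text{where}\quad
\Delta=\eps_J+\sum_{j=1}^J\rho_j+\sum_{j=1}^J\eps_j\sqrt{H_j/k}.
\]
\end{prop}

\begin{proof}
Let $\xi_j$ be the class of $\Gamma_j$ on $\EE$, and a special symbol
off $\EE$. It takes at most $e^{2H_j}$ values. Let $\pi_j$ be the
average over $l$ of the conditional law of $(x_l,y_l)$ given $\xi_j$,
and let $\mu_j,\nu_j$ be its marginals. We apply Lemma~\ref{lem:cond}
to each of the two samples. Since $\Prob(\EE)\ge1/4$, there is an
outcome in $\EE$ at which each $\xi_j$ takes a value of positive
probability and
\begin{equation}\label{hell}
\sum_j\eps_j\bigl(h(\mu_j)+h(\nu_j)\bigr)\le 8\sum_j\eps_j\sqrt{2H_j/k}.
\end{equation}

By (i), we have $\|X_j\|^2,\|Y_j\|^2\le3/2$ and hence
$\|\Gamma_j\|\le3$ everywhere on $\EE$. From now on we fix the outcome
just chosen, so that $X_j$, $Y_j$, $\Gamma_j$ and $\pi_j$ are no longer
random. The matrix $\bar\Gamma_j=\int w_jw_j^\top d\pi_j$ is an average
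of matrices in the class of $\Gamma_j$. Therefore
\begin{equation}\label{bar}
\|\bar\Gamma_j\|\le3\qquad\text{and}\qquad
L_j\bar\Gamma_jL_j\preceq9L_j\Gamma_jL_j+\rho_j^2I.
\end{equation}

We apply Lemma~\ref{lem:transport} to
\[
u_i(x)=X_i\varphi_i(\Lambda_i)f_i(x),\qquad
v_i(y)=Y_i\varphi_i(\Lambda_i')g_i(y).
\]
These vanish for $i=0$, because no eigenvalue exceeds $1$ in absolute
value. For $i\le j$ we also have $u_i=X_j\varphi_i(\Lambda_j)f_j$, and
similarly for $v_i$. Since $\int f_jf_j^\top d\mu=I$, it follows from
\eqref{cutoff} and \eqref{bar} that we may take $b_j=9\eps_j$.

Next let $i\le j$. By \eqref{cutoff}, $u_i-v_i=BL_jw_j$ for a matrix
$B$ with $\|B\|^2\le3$. For a unit vector $\zeta$, the number
$\langle\zeta,u_i(x_l)-v_i(y_l)\rangle$ is $\sqrt k$ times the $l$-th
coordinate of $(K_i-K_i')\zeta$. Hence \eqref{bar} and (ii) give
\begin{align*}
\int\langle\zeta,u_i-v_i\rangle^2\,d\pi_j
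&\le 9\,\zeta^\top BL_j\Gamma_jL_jB^\top\zeta+3\rho_j^2\\
&=9|(K_i-K_i')\zeta|^2+3\rho_j^2\le12\rho_j^2 .
\end{align*}
So we may take $a_j=4\rho_j$. In view of \eqref{hell}, we obtain an
overlay $\pi$ with
\begin{equation}\label{rows}
\int|\langle\zeta,u_J-v_J\rangle|\,d\pi\le C\Delta|\zeta|
\qquad\text{for all }\zeta\in\R^k.
\end{equation}

It remains to bound $D_\pi(s,s')$ when $|s|,|s'|\le1$. Drop the index
$J$ from $f,g,X,Y$, and write $A=\varphi_J(\Lambda_J)$ and
$A'=\varphi_J(\Lambda_J')$. Put
\begin{equation}\label{pq}
p=\int sf\,d\pi,\quad q=\int sg\,d\pi,\quad
p'=\int s'f\,d\pi,\quad q'=\int s'g\,d\pi .
\end{equation}
These vectors have length at most $1$, by Bessel's inequality. Since
$\|U-\varphi_J(U)\|\le2\eps_J$, and likewise for $W$, the number
$D_\pi(s,s')$ differs from $p^\top Ap'-q^\top A'q'$ by at most
$4\eps_J$. By (i) there are $\zeta,\zeta'\in\R^k$ of length at most
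$\sqrt2$ with $X^\top\zeta=p$ and $Y^\top\zeta'=q'$. Then
\begin{align*}
\int s'\langle\zeta,u_J-v_J\rangle\,d\pi
&=p^\top Ap'-\zeta^\top K_J'\zeta',\\
\int s\langle\zeta',u_J-v_J\rangle\,d\pi
&=\zeta^\top K_J\zeta'-q^\top A'q'.
\end{align*}
Adding these identities and using \eqref{rows} and (ii), we get
$|p^\top Ap'-q^\top A'q'|\le C\Delta+2\rho_J$. This proves the
proposition.
\end{proof}

\section{Sampling}\label{sec:sampling}

\subsection{Recovering the Truncations from the Sample}

Let $U\in\WW_{[0,1]}$. Let $A$ be the adjacency matrix of $\bG(k,U)$,
generated from the uniform sample $(x_l)$, and let $M=A/k$. To verify
condition (ii) of Proposition~\ref{prop:main}, we show that $K_j$ is
close to $\varphi_j(M)$, a matrix that depends only on the graph.
Comparisons of this kind between an integral operator and a sampled
matrix go back to Koltchinskii and Gin\'e \cite{KG}.

\begin{lemma}\label{lem:spec}
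Let $k\ge2$ and $\eta=7/\sqrt k$, and suppose that $\eps_J^2\ge2\eta$.
With probability at least $7/8$, we have $\|X_J^\top X_J-I\|\le1/2$ and
\[
\|K_j-\varphi_j(M)\|\le C\eta/\eps_j\qquad\text{for all }1\le j\le J.
\]
\end{lemma}

\begin{proof}
Define $\Phi:L^2(\mu)\to\R^k$ by
$(\Phi s)_l=k^{-1/2}\langle U_{x_l},s\rangle$. We begin with three
second moment estimates.

First, $\Phi^*\Phi$ is the average of the independent operators
$U_{x_l}\otimes U_{x_l}$. These have mean $U^2$ (the operator square)
and Hilbert--Schmidt norm at most $1$. So
$\E\|\Phi^*\Phi-U^2\|_\HS^2\le1/k$.

Second,
\[
\|M\Phi-\Phi U\|_\HS^2=\frac1k\sum_l
\Bigl\|\frac1k\sum_mA_{lm}U_{x_m}-UU_{x_l}\Bigr\|_{L^2(\mu)}^2 .
\]
Given $x_l$, the $k-1$ functions $A_{lm}U_{x_m}$ with $m\ne l$ are
independent, with mean $UU_{x_l}$ and norm at most $1$. So the
expectation is at most $(k-1)/k^2+1/k^2=1/k$.

Third, the $(l,l')$ entry of $k(M^2-\Phi\Phi^*)$ is
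\[
\frac1k\sum_mA_{lm}A_{ml'}-\langle U_{x_l},U_{x_{l'}}\rangle .
\]
For $l\ne l'$, conditioning on $x_l$ and $x_{l'}$ shows that its second
moment is at most $(k-2)/k^2+4/k^2\le2/k$. For $l=l'$ its absolute
value is at most $1$. So $\E\|M^2-\Phi\Phi^*\|_\HS^2\le3/k$.

By Markov's inequality, with probability at least $7/8$,
\begin{equation}\label{three}
\|\Phi^*\Phi-U^2\|_\HS\le\eta,\qquad\|M\Phi-\Phi U\|_\HS\le\eta,\qquad
\|M^2-\Phi\Phi^*\|_\HS\le\eta .
\end{equation}
Assume that this holds. The compression of $\Phi^*\Phi-U^2$ to the
eigenfunctions in $f_J$ is $\Lambda_J(X_J^\top X_J-I)\Lambda_J$. Hence
$\|X_J^\top X_J-I\|\le\eta/\eps_J^2\le1/2$.

Fix $j\le J$, and put $\eps=\eps_j$ and $\omega(t)=\varphi_j(t)/t^2$,
with $\omega(0)=0$. Then $|\omega(t)|\le1/\eps$ and
$|\omega'(t)|\le C(|t|+\eps)^{-2}$. It follows that
\begin{equation}\label{omega}
|\omega(\lambda)-\omega(t)|\,(|\lambda|+\eps)\le
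\frac C\eps|\lambda-t|\qquad\text{for all }\lambda,t\in\R .
\end{equation}
(Use the bound on $\omega$ if $|\lambda-t|\ge(|\lambda|+\eps)/2$, and
the bound on $\omega'$ otherwise.) We have $K_j=\Phi\omega(U)\Phi^*$,
and so
\[
K_j-\varphi_j(M)=Q\Phi^*+\omega(M)(\Phi\Phi^*-M^2),\qquad
\text{where } Q=\Phi\omega(U)-\omega(M)\Phi .
\]
The second term has norm at most $\eta/\eps$. By \eqref{three},
$\Phi^*\Phi\preceq(|U|+\eps I)^2$, where $|U|=(U^2)^{1/2}$. Hence
$\|Q\Phi^*\|_\HS\le\|Q(|U|+\eps I)\|_\HS$.

Write $\Phi$ as a matrix in orthonormal eigenbases of $M$ and $U$, and
consider the entry belonging to eigenvalues $t$ of $M$ and $\lambda$ of
$U$. Passing to $Q(|U|+\eps I)$ multiplies it by
$(\omega(\lambda)-\omega(t))(|\lambda|+\eps)$. Passing to
$\Phi U-M\Phi$ multiplies it by $\lambda-t$. So \eqref{omega} and
\eqref{three} give $\|Q\Phi^*\|_\HS\le C\eta/\eps$.
\end{proof}

For step functions we need an estimate that reaches eigenvalues of size
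close to $k^{-1/2}$. Its proof is in the appendix.

\begin{lemma}\label{lem:spec-step}
Let $k\ge2$, and suppose that $U$ has at most $N$ steps. Let
$\tau=5\sqrt{\log(kN)/k}\le1/4$, and let $J$ be the largest integer
with $\eps_J\ge2\tau$. With probability at least $7/8$, we have
$\|X_J^\top X_J-I\|\le1/2$ and
\[
\|K_j-\varphi_j(M)\|\le CJ\tau\qquad\text{for all }1\le j\le J.
\]
\end{lemma}

\subsection{Proof of Theorem~\ref{thm:sample}}

Couple $\bG(k,U)$ and $\bG(k,W)$ so that they are equal with
probability at least $1/2$. Then draw $(x_l)$ from its conditional law
given the first graph, and $(y_l)$ from its conditional law given the
second. Both are uniform samples.

\subsubsection{General Graphons}

Let $\eta=7/\sqrt k$, and let $J$ be the largest integer with
$\eps_J^2\ge2\eta$. We may assume that $k$ is so large that $J\ge1$.
Note that $\eps_J$ is within a constant factor of $k^{-1/4}$.

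Let $\EE$ be the event that the two graphs are equal and the conclusion
of Lemma~\ref{lem:spec} holds for both graphons. Then
$\Prob(\EE)\ge1/4$. Conditions (i) and (ii) of
Proposition~\ref{prop:main} hold with $\rho_j=C_0\theta_j$, where
$\theta_j=\eps_J^2/\eps_j$ and $C_0\ge2$ is an absolute constant.

We verify (iii) by comparing volumes. Write $d=d_j$, and let
$\ell_1,\dots,\ell_d$ be the diagonal entries of $L_j$. On $d\times d$
matrices, consider the norm
$\|\Gamma\|_*=\theta_j^{-2}\|L_j\Gamma L_j\|$. Since
$\ell_a>\eps_j\ge\theta_j$, we have $\|\Gamma\|\le\|\Gamma\|_*$. Take a
maximal subset of $\{\Gamma:\|\Gamma\|\le3\}$ whose points are at
$\|\cdot\|_*$-distance more than $1$ from each other. The
$\|\cdot\|_*$-balls of radius $1/2$ around these points are disjoint
and lie in $\{\Gamma:\|\Gamma\|\le7/2\}$. So the number of points is at
most
\[
7^{d^2}\prod_{a,b=1}^d\frac{\ell_a\ell_b}{\theta_j^2}.
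\]
We have $d\le2\eps_j^{-2}$ and $\eps_j/\theta_j=4^{J-j}$. Moreover,
\eqref{bessel} gives
\[
\sum_a\log(\ell_a/\eps_j)\le\sum_a\ell_a^2/\eps_j^2\le2\eps_j^{-2}.
\]
Hence the logarithm of the number of points is at most
$H_j=C\eps_j^{-4}(1+J-j)$. Assign each value of $\Gamma_j$ to the first
point within $\|\cdot\|_*$-distance $1$ of it. Two members of one class
then satisfy $\|L_j(\Gamma'-\Gamma)L_j\|\le2\theta_j^2\le\rho_j^2$.
Since $\Gamma\succeq0$, this implies (iii).

Proposition~\ref{prop:main} now yields
\[
\delta_\square(U,W)\le C\Bigl(\eps_J+\sum_{j=1}^J\frac{\eps_J^2}{\eps_j}
+\sum_{j=1}^J\frac{\sqrt{1+J-j}}{\eps_j\sqrt k}\Bigr)
\le C\Bigl(\eps_J+\frac1{\eps_J\sqrt k}\Bigr)\le\frac{C}{k^{1/4}}.
\]

\subsubsection{Step Functions}

Let $\tau$ and $J$ be as in Lemma~\ref{lem:spec-step}; if $\tau>1/4$,
the assertion is trivial. Define $\EE$ as before, with
Lemma~\ref{lem:spec-step} in place of Lemma~\ref{lem:spec}. Then (i)
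and (ii) hold with $\rho_j=CJ\tau\ge k^{-1/2}$.

For (iii) we use the following theorem of Batson, Spielman and
Srivastava \cite{BSS}. If $\Gamma=\sum_lz_lz_l^\top$ with
$z_l\in\R^d$, then there are weights $s_l\ge0$, at most $4d$ of them
nonzero, such that
$\Gamma\preceq\sum_ls_lz_lz_l^\top\preceq9\Gamma$.

The function $w_j$ takes at most $N^2$ values, and $d=d_j\le2N$. We may
assume that $d\ge1$. For each of the finitely many values $\Gamma$ of
$\Gamma_j$ on $\EE$, we can therefore choose
\[
\tilde\Gamma=\sum_{i=1}^{4d}c_i\zeta_i\zeta_i^\top
\qquad\text{with}\qquad\Gamma\preceq\tilde\Gamma\preceq9\Gamma,
\]
where $c_i\ge0$ and the $\zeta_i$ belong to a fixed set of at most
$N^2$ unit vectors. Since $\|\Gamma\|\le3$, we have $c_i\le27$.
Classify $\Gamma$ by the list of the vectors $\zeta_i$ and the integers
$\lfloor4dkc_i\rfloor$. Two members of one class satisfy
\[
\Gamma'\preceq\tilde\Gamma'\preceq\tilde\Gamma+I/k\preceq9\Gamma+I/k,
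\]
which gives the inequality in (iii) because $\|L_j\|\le1$. There are at
most $(109dkN^2)^{4d}$ classes, so we can take
$H_j=C\eps_j^{-2}\log(kN)$. Proposition~\ref{prop:main} gives
$\delta_\square(U,W)\le CJ^2\tau$. Since $J\le\log_2k$, the proof is
complete. \hfill$\square$

\subsection{Proof of Theorem~\ref{thm:count}}

Let $\tilde U=(1+U)/2$, $\tilde W=(1+W)/2$ and $m=\binom k2$. For a
graph $G$ on $[k]$, expanding the product of the factors
$(1\pm U(x_i,x_j))/2$ gives
\[
\Prob\bigl(\bG(k,\tilde U)=G\bigr)
=2^{-m}\sum_F(-1)^{|E(F)\setminus E(G)|}\,t(F,U),
\]
where $F$ runs over the graphs on $[k]$. The signs, viewed as functions
of $G$, are the characters of $\{0,1\}^m$. By Cauchy--Schwarz and
Parseval's identity,
\[
2\tv\bigl(\bG(k,\tilde U),\bG(k,\tilde W)\bigr)\le
\Bigl(\sum_F\bigl(t(F,U)-t(F,W)\bigr)^2\Bigr)^{1/2}
\le2^{m/2-k^2/4}\le1 .
\]
So Theorem~\ref{thm:sample} applies to $\tilde U$ and $\tilde W$, and
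$\delta_\square(U,W)=2\delta_\square(\tilde U,\tilde W)$.
\hfill$\square$

\section{Densities of Graphs with Bounded Degree}\label{sec:degree}

\subsection{Proof of Theorem~\ref{thm:degree}(a)}

We show that the eigenfunctions of $U$ and $W$ have the same joint
moments up to order $k$, and then couple them. The use of subdivided
edges to extract spectral information comes from \cite{LS,BCL}, and the
link between graph parameters and orthogonal invariants from
\cite{Sz2}. The comparison of Gaussian convolutions through moments is
a known tool in statistics; see \cite{BNR,WY}.

Cycles have maximum degree $2$, and $t(C_m,U)=\sum_a\lambda_a^m$ for
$m\ge3$. So $U$ and $W$ have the same nonzero eigenvalues, with the
same multiplicities. Fix $\eps>0$. Let $\Lambda$ be the diagonal matrix
of the eigenvalues of absolute value greater than $\eps$, and let
$f,g:[0,1]\to\R^r$ be the corresponding vectors of eigenfunctions of
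$U$ and $W$. We write $f^\lambda$ and $g^\lambda$ for the parts that
belong to the eigenvalue $\lambda$.

\begin{lemma}\label{lem:moments}
The eigenfunctions of $W$ can be chosen so that
$\int f^{\otimes l}d\mu=\int g^{\otimes l}d\mu$ for all $l\le k$.
\end{lemma}

\begin{proof}
Let $H$ be a multigraph of maximum degree at most $k$, where loops are
allowed and count twice. Replace each edge $e$ by a path of length
$m_e\ge3$. We get a simple graph of maximum degree at most $k$, whose
density in $U$ is
\[
\int\prod_{e=ab\in E(H)}\langle U_{x_a},U^{m_e-2}U_{x_b}\rangle\,dx .
\]
This integral is the same for $W$. By linearity, this remains true if
the powers $U^{m_e-2}$ are replaced by arbitrary polynomials in $U$
without constant term. Assign a nonzero eigenvalue $\lambda_e$ to each
edge. It is an isolated point of the common spectrum, so such
polynomials approximate $\lambda_e^{-2}{\bf 1}_{\{\lambda_e\}}$
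uniformly on the spectrum. In the limit we obtain
\begin{equation}\label{contr}
\int\prod_{e=ab}\langle f^{\lambda_e}(x_a),f^{\lambda_e}(x_b)\rangle\,dx
=\int\prod_{e=ab}\langle g^{\lambda_e}(y_a),g^{\lambda_e}(y_b)\rangle\,dy .
\end{equation}

Let $\cal O$ be the product of the orthogonal groups of the eigenspaces
of $\Lambda$. It acts on tuples $(T_1,\dots,T_k)$, where $T_l$ is a
symmetric tensor of order $l$ over $\R^r$. By the First Fundamental
Theorem for the orthogonal group \cite{Weyl}, applied to each factor,
every invariant polynomial is a linear combination of complete
contractions. Here a complete contraction is formed by taking a tensor
product of copies of the $T_l$, pairing up all indices, and summing
each pair over the coordinates of one eigenspace. For
$T_l=\int f^{\otimes l}d\mu$, such a contraction is the left hand side
of \eqref{contr}, with a node of $H$ for each copy and an edge for each
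pair.

Thus all invariant polynomials agree on the moment tuples of $f$ and
$g$. Invariant polynomials separate the orbits of a compact group, so
an element of $\cal O$ maps the second tuple to the first. Applying it
to $g$ is a change of eigenbasis.
\end{proof}

Let $x,y$ have law $\mu$, and put $a=\Lambda f(x)$ and
$b=\Lambda g(y)$. By \eqref{bessel}, $|a|,|b|\le1$. Let
$\sigma^2=4e/k$. Let $\gamma$ and $\gamma'$ have law $N(0,\sigma^2I)$,
with $\gamma$ independent of $x$ and $\gamma'$ independent of $y$. The
density of $N(z,\sigma^2I)$ with respect to $N(0,\sigma^2I)$ is a
function $P_z$ that satisfies
$\E\,P_z(\gamma)P_{z'}(\gamma)=\exp(\langle z,z'\rangle/\sigma^2)$.
Expanding the exponential, we see that the densities of $a+\gamma$ and
$b+\gamma'$ have squared $L^2$ distance
\[
\sum_{l\ge0}\frac{|\E a^{\otimes l}-\E b^{\otimes l}|^2}{\sigma^{2l}\,l!}
\le4\sum_{l>k}\Bigl(\frac e{\sigma^2l}\Bigr)^l\le\frac43\,4^{-k},
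\]
where we used Lemma~\ref{lem:moments}. Hence $(x,\gamma)$ and
$(y,\gamma')$ can be coupled so that $a+\gamma=b+\gamma'$ except with
probability at most $2^{-k}$. Let $\pi$ be the resulting law of
$(x,y)$. For every unit vector $\zeta$,
\[
\int|\langle\zeta,a-b\rangle|\,d\pi\le
\E|\langle\zeta,\gamma\rangle|+\E|\langle\zeta,\gamma'\rangle|+2^{1-k}
\le1.6\,\sigma+2^{1-k}\le\frac6{\sqrt k}.
\]
For $|s|,|s'|\le1$, define $p,q,p',q'$ by \eqref{pq}. Up to an error of
at most $2\eps$, the number $D_\pi(s,s')$ equals
\[
p^\top\Lambda p'-q^\top\Lambda q'
=\int s\langle p',a-b\rangle\,d\pi+\int s'\langle q,a-b\rangle\,d\pi .
\]
So $\delta_\square(U,W)\le2\eps+12/\sqrt k$, and we let $\eps\to0$.
\hfill$\square$

\subsection{Proof of Theorem~\ref{thm:degree}(b)}

We compare the discrete cube with a $k$-wise independent code. The
distance is bounded from below by showing that the graph of the cube is
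far from every graphon with few steps. Related arguments appear in the
lower bounds of \cite{CF,KV}.

Let $n=10k$. We have $\sum_{i<k}\binom ni\le2^{0.47n}<2^{n/2}$. So the
greedy procedure of Gilbert and Varshamov gives $n$ vectors in
${\mathbb F}_2^{n/2}$, any $k$ of which are linearly independent. Let
${\cal C}\subset\{0,1\}^n$ be the row space of the matrix with these
columns. Then $|{\cal C}|\le2^{n/2}$, and any $k$ coordinates of a
uniformly random word of $\cal C$ are independent fair bits.

For ${\cal A}\subseteq\{0,1\}^n$, define a bipartite graph $G_{\cal A}$
with classes of equal size as follows. One class contains $n$ copies of
each word $z\in\cal A$. The other contains $|{\cal A}|$ copies of each
coordinate $i\in[n]$. Copies of $z$ and $i$ are adjacent when $z_i=1$.
Let $G=G_{\{0,1\}^n}$ and $G'=G_{\cal C}$.

Let $F$ have maximum degree at most $k$, and consider a random map from
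$V(F)$ to either graph. Reveal which nodes go to the coordinate class,
and to which coordinates. This information has the same law for $G$ and
$G'$. If some edge has both ends in one class, the map is not a
homomorphism. Otherwise each remaining node preserves its edges
independently with probability $2^{-d}$, where $d\le k$ is the number
of distinct coordinates assigned to its neighbors. This holds for both
graphs, so $t(F,G)=t(F,G')$.

Let $U,W$ be the step functions of $G,G'$, and let $\pi$ be any
overlay. Let $I_i$ be the set of points that represent the coordinate
$i$ in $U$, so that $\mu(I_i)=1/(2n)$. Let $S$ be the set of points $x$
that represent a word $z(x)$ in $U$. Define $w(y)\in\R^n$ by
\[
w_i(y)=2n\int_{I_i\times[0,1]}W(y,y')\,d\pi(x',y').
\]
This vector takes at most $|{\cal C}|+n\le2^{n/2+1}$ values. A word $z$
with $|z-w|^2<n/80$ differs from a nearest $0$-$1$ vector to $w$ in
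fewer than $n/20$ places. So for each value $w$ there are at most
$2^{0.29n}$ such words, and at most $2^{0.79n+1}\le2^{n-1}$ in all.
Consequently, on a subset of $S$ of measure at least $1/4$, we have
$|z(x)-w(y)|\ge\sqrt{n/80}$ for all $y$.

Take independent random signs $\sigma_i$, and let
$s'(x',y')=\sum_i\sigma_i{\bf 1}_{I_i}(x')$. Let $s(x,y)$ be the sign
of $\sum_i\sigma_i(z_i(x)-w_i(y))$ for $x\in S$, and $0$ otherwise. By
Khintchine's inequality $\E|\sum_i\sigma_ic_i|\ge|c|/\sqrt2$,
\begin{align*}
\E\,D_\pi(s,s')&=\frac1{2n}\int_{S\times[0,1]}
\E\Bigl|\sum_i\sigma_i\bigl(z_i(x)-w_i(y)\bigr)\Bigr|\,d\pi\\
&\ge\frac1{2n}\cdot\frac14\cdot\sqrt{\frac n{160}}=\frac1{320\sqrt k}.
\end{align*}
Passing to indicator functions loses a factor of at most $4$.
\hfill$\square$

\section{Concluding Remarks}

\subsection{The Optimal Exponent}

Let $\delta(k)$ be the supremum of $\delta_\square(U,W)$ over all
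$U,W\in\WW_{[0,1]}$ in which every $k$-node graph has the same density.
We have shown that
\[
\frac1{1280}\,k^{-1/2}\le\delta(k)\le Ck^{-1/4}.
\]
We conjecture that $\delta(k)=k^{-1/2+o(1)}$, but we have not been able
to prove this. By Theorem~\ref{thm:count}(b), a counterexample would
need at least $\exp(k^c)$ steps for some $c>0$.

The main obstacle is condition (iii) of Proposition~\ref{prop:main}.
There may be $d\approx\eps^{-2}$ eigenvalues of size about $\eps$, and
we spend about $d^2$ bits to describe the rotation that aligns the two
sets of eigenfunctions. For step functions, about $d\log(kN)$ bits
suffice. In Theorem~\ref{thm:degree}(a) invariant theory supplies the
rotation, but it uses graphs with arbitrarily many nodes.

\subsection{Distinguishing Versus Estimating}

By \cite{KV}, estimating an unknown graphon to within $\eps$ in the cut
distance requires a sample whose size is exponential in $1/\eps^2$.
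This does not conflict with Theorem~\ref{thm:sample}, because the test
provided by that theorem depends on both $U$ and $W$. A single sample
determines the graphon only to logarithmic accuracy, whereas the
distribution of the sample determines it to polynomial accuracy.

\section{Appendix}

\subsection{Proof of Lemma~\ref{lem:spec-step}}

We use the matrix Chernoff bounds \cite[Theorem 5.1.1]{Tr} in the
following form. Let $z_1,\dots,z_k$ be independent copies of a random
vector $z\in\R^d$ with $|z|\le b$. Put $\Sigma=\E zz^\top$ and
$\hat\Sigma=\frac1k\sum_lz_lz_l^\top$. Then
\begin{equation}\label{ch1}
\E\|\hat\Sigma\|\le2\|\Sigma\|+\frac{b^2\log d}k .
\end{equation}
If $\Sigma=I$ and $0<t<1$, then also
\begin{equation}\label{ch2}
\Prob\bigl(\|\hat\Sigma-I\|>t\bigr)\le2d\exp\bigl(-t^2k/(3b^2)\bigr).
\end{equation}

Apply \eqref{ch2} to $f_j$, with $b=1/\eps_j$, $t=\tau/\eps_j$ and
$d\le N$. Except with probability $2NJ(kN)^{-8}\le1/16$, we get
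\begin{equation}\label{gram}
\|X_j^\top X_j-I\|\le\tau/\eps_j\le1/2\qquad\text{for all }j\le J.
\end{equation}

Next we show that
\begin{equation}\label{tail}
\E\|M-X_J\Lambda_JX_J^\top\|\le C\tau .
\end{equation}
Let $R(x,x')=U(x,x')-f_J(x)^\top\Lambda_Jf_J(x')$. This kernel has the
same steps as $U$, its operator norm is at most $\eps_J\le4\tau$, and
its rows $R_x$ have $L^2$ norm at most $1$. The matrix in \eqref{tail}
is a sum of three matrices. The first is diagonal, with entries of
absolute value at most $1/(k\eps_J)\le\tau$. The second has
off-diagonal entries $(A_{lm}-U(x_l,x_m))/k$. Given the points, these
are independent for $l<m$, centered and bounded by $1/k$, so its
expected norm is at most $C/\sqrt k$ \cite[Section 4.4]{Ver}. The
third, call it $B$, has zero diagonal and off-diagonal entries
$R(x_l,x_m)/k$.

For $S\subseteq[k]$, let $P_S$ be the coordinate projection. Then $B$
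is $4$ times the average of $P_SBP_{[k]\setminus S}$ over all $S$.
Hence $\E\|B\|\le4\E\|B'\|$, where $B'=(R(x_l,x_m')/k)_{l,m}$ and
$(x_m')$ is an independent uniform sample. Let $X_J'$ be the analogue
of $X_J$ for this sample, and let
\[
z(x)=k^{-1/2}\bigl(R(x,x_m')\bigr)_m
=k^{-1/2}\bigl(U(x,x_m')\bigr)_m-X_J'\Lambda_Jf_J(x).
\]
Then $|z(x)|\le1+\|X_J'\|$ and
$B'^\top B'=\frac1k\sum_lz(x_l)z(x_l)^\top$. The matrix
$\int zz^\top d\mu$ has the same norm as
$\frac1k\sum_mR_{x_m'}\otimes R_{x_m'}$, which acts on a space of
dimension at most $N$ and has mean $R^2$. We apply \eqref{ch1} first to
$(x_l)$, with $(x_m')$ fixed, and then to $(x_m')$. This gives
\[
\E\|B'\|^2\le2\Bigl(2\eps_J^2+\frac{\log N}k\Bigr)
+\frac{\log k}k\,\E\bigl(1+\|X_J'\|\bigr)^2 .
\]
By \eqref{ch1} again, $\E\|X_J'\|^2\le2+\log N/(k\eps_J^2)\le3$. So the
right hand side is at most $C\tau^2$, and \eqref{tail} follows.

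By Markov's inequality, with probability at least $7/8$ we have both
\eqref{gram} and $\|M-X_J\Lambda_JX_J^\top\|\le C\tau$. Assume this. We
orthonormalize the columns of $X_J$, one scale at a time.

Let $Z_j$ consist of the columns of $X_j$ that are not in $X_{j-1}$,
let $\Pi$ be the orthogonal projection onto the column space of
$X_{j-1}$, and put $t=\tau/\eps_j$. By \eqref{gram},
$\|\Pi Z_j\|\le\sqrt2\,t$. The Gram matrix of $(I-\Pi)Z_j$ is a Schur
complement in $X_j^\top X_j$, so its spectrum lies in $[1-t,1+t]$.
Hence the isometric factor $\tilde Z_j$ in the polar decomposition of
$(I-\Pi)Z_j$ satisfies $\|\tilde Z_j-Z_j\|\le3\tau/\eps_j$.

Replacing each $Z_j$ by $\tilde Z_j$ turns $X_J$ into a matrix
$\tilde X$ with orthonormal columns. The eigenvalues that belong to
$Z_j$ have absolute value at most $2\eps_j$. Summing over the $J$
blocks, we find that
\[
\|X_J\varphi(\Lambda_J)X_J^\top
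-\tilde X\varphi(\Lambda_J)\tilde X^\top\|\le CJ\tau
\]
for every function $\varphi$ with $|\varphi(\lambda)|\le|\lambda|$. Put
$\tilde M=\tilde X\Lambda_J\tilde X^\top$. Taking $\varphi$ to be the
identity and then $\varphi_j$, we get
\[
\|M-\tilde M\|\le CJ\tau\qquad\text{and}\qquad
\|K_j-\varphi_j(\tilde M)\|\le CJ\tau .
\]

Finally, the function $\lambda\chi(\lambda)$ is smooth and compactly
supported, so it equals $\int e^{is\lambda}c(s)\,ds$ for some $c$ with
$\int|s\,c(s)|\,ds<\infty$. For symmetric matrices $P,P'$ we have
$\|e^{isP}-e^{isP'}\|\le|s|\,\|P-P'\|$. Applying this to $M/\eps_j$ and
$\tilde M/\eps_j$ gives
$\|\varphi_j(M)-\varphi_j(\tilde M)\|\le C\|M-\tilde M\|$, with $C$
independent of $j$. This proves the lemma. \hfill$\square$

\end{document}
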